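\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand\CC{\mathbb C}
\newcommand\RR{\mathbb R}
\newcommand\cP{\mathbb{CP}}
\newcommand\rP{\mathbb{RP}}

\begin{document}

\title{On the \L ojasiewicz exponent of real polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the \L ojasiewicz exponent of a real polynomial of degree $d$ in two variables at an isolated zero is at most $\frac34d^2$, and that the coefficient $\frac34$ is best possible. In $n$ variables, if the zero is an isolated complex critical point, the leading coefficient in the B\'ezout-type bound can be divided by a factor of order $\sqrt n$.
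\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Let $f$ be a real polynomial in $n\ge2$ variables having an isolated real zero at the origin. The \emph{\L ojasiewicz exponent} $L(f)$ is the least number $L$ such that
$$|f(x)|\ge c\|x\|^{L}$$
for some $c>0$ and all small $x\in\RR^n$. Equivalently, the minimum of $|f|$ on the sphere of radius $\rho$ has order $\rho^{L(f)}$ as $\rho\to0$.

In 1999 J.~Gwo\'zdziewicz obtained the following estimate, see \cite{Gw1}.

\begin{theorem}\label{th:gw}
If $f$ has degree $d$, then $L(f)\le(d-1)^n+1$.
\end{theorem}

For even $d$ the polynomial $x_1^d+\sum_{i=2}^n(x_{i-1}-x_i^{d/2})^2$ has exponent $2(d/2)^n$. J.~Koll\'ar \cite{Ko} observed that this example is not always the worst one: a plane sextic of H.~Yoshihara \cite{Yo} has exponent $20$ rather than $18$. He raised the following question.

\medskip
\noindent{\bf Main Problem.} What is the best exponent in Theorem~\ref{th:gw}?

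\medskip
The analogous question on the decay of a polynomial at infinity is discussed in \cite{Gw2} and \cite{JK}. Koll\'ar also noticed that all the examples with a large exponent known to him have a critical point of type $A_m$, in which case $L(f)=m+1$, and asked whether other types can be extremal. For points of type $A_m$ the spectral bound of A.~Varchenko \cite{Va} is stronger than Theorem~\ref{th:gw}. For complex plane curves it gives $m\le\frac34d^2+O(d)$, and curves with $m\sim\frac{15}{28}d^2$ and $m\sim\frac7{12}d^2$ were constructed in \cite{GN} and \cite{Or}, respectively.

Below we extend the spectral bound from $m$ to the \L ojasiewicz exponent of an arbitrary isolated critical point, and we solve the Main Problem for $n=2$ up to a term linear in $d$. Two more pieces of notation are needed.

\medskip
\noindent{\bf Definition.} For a holomorphic germ $f:(\CC^n,0)\to(\CC,0)$ with an isolated critical point, the \emph{gradient exponent} $\theta(f)$ is the least number $\theta$ such that $\|\nabla f(x)\|\ge c\|x\|^\theta$ for some $c>0$ and all small $x\in\CC^n$.

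\medskip
\noindent{\bf Definition.} Let $N_n(d)$ be the largest number of integer vectors $(i_1,\dots,i_n)$, $1\le i_j\le d-1$, whose sums $i_1+\dots+i_n$ belong to one block of $d$ consecutive integers.

\medskip
For fixed $n$ one has $N_n(d)=a_nd^n+O(d^{n-1})$, where $a_n$ is the volume of the slab $|\sum x_j-\frac n2|\le\frac12$ in the cube $[0,1]^n$. Thus $a_2=\frac34$, $a_3=\frac23$, and $a_n\sim\sqrt{6/(\pi n)}$ as $n\to\infty$.

\begin{theorem}\label{th:n}
Let $f$ be a complex polynomial of degree $d\ge3$ in $n$ variables, such that $f(0)=0$ and the origin is an isolated critical point of $f$ in $\CC^n$. Then
$$\theta(f)\le 3\,\frac{d-1}{d-2}\,N_n(d).$$
If the projective hypersurface defined by $f$ has only finitely many singular points, then $\theta(f)\le N_n(d)$. If $f$ is real and the origin is an isolated real zero, both bounds hold for $L(f)-1$ as well.
\end{theorem}

Theorem~\ref{th:n} rests on a local statement which does not involve the degree.

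\begin{proposition}\label{prop:spec}
For every isolated critical point $f$ there is an interval $(a,a+1]$ containing at least $\theta(f)$ spectral numbers of $f$, counted with multiplicities.
\end{proposition}

Our main result concerns the plane. It requires no assumption on complex singularities.

\begin{theorem}\label{th:main}
Let $L(d)$ be the supremum of $L(f)$ over all real polynomials of degree at most $d$ in two variables with an isolated real zero at the origin. Then $L(d)\le\frac34d^2$ for all $d\ge2$, and $L(d)\ge\frac34(d-11)^2$ for $d\ge16$. In particular,
$$L(d)=\tfrac34d^2+O(d).$$
\end{theorem}

\begin{corollary}\label{cor:inf}
A real polynomial $f$ of degree $d\ge2$ in two variables with compact real zero set satisfies $|f(x)|\ge c\|x\|^{d-3d^2/4}$ for some $c>0$ and all large $x\in\RR^2$. For every $d\ge16$ divisible by $8$ there is a polynomial of degree at most $d$ which is positive on $\RR^2$ and has order $\|x\|^{d-3(d-4)^2/4}$ along an unbounded arc.
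\end{corollary}

In \S\ref{sc:pr} we prove Proposition~\ref{prop:spec}, Theorem~\ref{th:n} and all the upper bounds, and reduce the lower bounds to the existence of certain nonnegative ternary forms. These forms are constructed in \S\ref{sc:forms}. The questions which we leave open, including the Main Problem for $n\ge3$, are collected in \S\ref{sc:rmk}.

\section{Proofs}\label{sc:pr}

We write $\mu$ for the Milnor number, and call the corank of the Hessian the \emph{corank} of a critical point. The notation $A\asymp B$ means that $A/B$ stays between two positive constants.

The \emph{spectrum} of an isolated critical point $f:(\CC^n,0)\to(\CC,0)$ is a collection of $\mu$ rational numbers, normalized here to lie in $(0,n)$. We use the following properties, see \cite{St1,St2,SS,Va}.

\begin{enumerate}
\item[(S1)] The spectrum is constant in families with constant $\mu$. In particular, it depends only on the hypersurface germ $\{f=0\}$.
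\item[(S2)] The spectrum of $f(x)+z^d$ consists of the numbers $s+j/d$, where $s$ runs through the spectrum of $f$ and $1\le j\le d-1$. The spectrum of $z^d$ consists of the numbers $j/d$.
\item[(S3)] If a singular point occurs in arbitrarily small deformations of $f$, then in each interval $(a,a+1]$ it has at most as many spectral numbers as $f$.
\item[(S4)] For an integer $p$, the number of spectral numbers in $(p,p+1)$ is the dimension of a graded piece of the Hodge filtration on $H^{n-1}(M)_{\ne1}$. Here $M$ is the Milnor fiber, and the subscript denotes the sum of the generalized eigenspaces of the monodromy with eigenvalues other than $1$.
\end{enumerate}

By (S2) and the splitting lemma, the spectrum of a point of corank $r\ge1$ lies in the open interval $(\frac{n-r}2,\frac{n+r}2)$, which has length $r$.

We also need a theorem of B.~Teissier \cite{Te}. In generic linear coordinates consider the branches $\Gamma_q$ at the origin of the polar curve $\partial_2f=\dots=\partial_nf=0$. Let $m_q$ be the multiplicity of $\Gamma_q$, and let $e_q$ be the order of $\nabla f$ on the normalization of $\Gamma_q$. Then
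\begin{equation}\label{eq:teissier}
\mu=\sum_qe_q,\qquad \theta(f)=\max_q\frac{e_q}{m_q}.
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:spec}]
We argue by induction on the corank $r$. If $r=0$, then $\theta(f)=\mu=1$. Let $r\ge1$. Choose a branch $\Gamma$ on which the maximum in \eqref{eq:teissier} is attained, and let $m$ be its multiplicity. Then $\mu\ge m\,\theta(f)$.

If $m\ge r$, cover the spectrum by $r$ intervals of the form $(a,a+1]$. One of them contains at least $\mu/r\ge\theta(f)$ spectral numbers.

Suppose that $m<r$. The embedding dimension of $\Gamma$ is at most $m$. Indeed, the quotient of its local ring by a generic linear form has length $m$, so the maximal ideal is generated by this form and at most $m-1$ further elements. Hence there are local coordinates $x_1,\dots,x_m,y_1,\dots,y_{n-m}$ such that all $y_j$ vanish on $\Gamma$. Put
$$f_\lambda=f+\lambda(y_1^2+\dots+y_{n-m}^2).$$
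For small $\lambda\ne0$ the origin is an isolated critical point of $f_\lambda$. Its corank is at most $m$, since the Hessian in the variables $y$ is nondegenerate. Moreover, $\nabla f_\lambda=\nabla f$ along $\Gamma$, whence $\theta(f_\lambda)\ge\theta(f)$. By the induction hypothesis, some interval $(a,a+1]$ contains at least $\theta(f)$ spectral numbers of $f_\lambda$. By (S3), the same is true for $f$.
\end{proof}

The first part of the next lemma is Varchenko's bound \cite{Va}, in the form given by (S3). The second part allows arbitrary singularities away from the origin.

\begin{lemma}\label{lm:count}
Let $f$ be a polynomial of degree $d\ge2$ with $f(0)=0$ and an isolated critical point at the origin. Let $\nu$ be the number of its spectral numbers in an interval $(a,a+1]$.
\begin{enumerate}
\item If the projective hypersurface defined by $f$ has finitely many singular points, then $\nu\le N_n(d)$.
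\item In any case, $(d-2)\nu\le3(d-1)N_n(d)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By (S1), we may make a projective change of coordinates fixing the origin and assume that the hyperplane at infinity is generic. Then the leading form $f_d$ has an isolated critical point. By (S1) and (S2), its spectrum consists of the numbers $(i_1+\dots+i_n)/d$ with $1\le i_j\le d-1$. The polynomials $t^df(x/t)$ form a deformation of $f_d$, and for $t\ne0$ they have the same singularity at the origin as $f$. Now apply (S3).

(2) Put $h=f(x)+z^d$. By (S2), the germ $h$ has at least $(d-2)\nu$ non-integer spectral numbers in $(a,a+2)$. This interval meets at most three intervals $(p,p+1)$ with integer $p$. It is therefore enough to show that each of the latter contains at most $(d-1)N_n(d)$ spectral numbers of $h$.

Let $H$ be the homogenization of $h$, let $G$ be a generic form of degree $d$, and consider the hypersurfaces $Y_t=\{H+tG=0\}\subset\cP^{n+1}$. They are smooth for small $t\ne0$. Near the origin the total space of this family is smooth, and $t$ equals $h$ up to a unit.

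The limit mixed Hodge structure $H^n_{\lim}$ is the cohomology of $Y_0$ with coefficients in the complex $\psi$ of nearby cycles. Up to a shift, $\psi$ underlies a mixed Hodge module \cite{Sa}. Its summand $\psi_{\ne1}$ is supported on the singular locus of $Y_0$, of which the origin is an isolated point. Hence $H^n(M)_{\ne1}$, where $M$ is the Milnor fiber of $t$ at the origin, is a direct summand of the mixed Hodge structure $(H^n_{\lim})_{\ne1}$. The latter lies in the primitive part of $H^n_{\lim}$, because the hyperplane class is invariant under the monodromy.

By (S1) and (S4), the number of spectral numbers of $h$ in $(p,p+1)$ is thus at most a primitive Hodge number of $Y_t$. Such a Hodge number is the number of solutions of
$$i_0+i_1+\dots+i_{n+1}=qd,\qquad 1\le i_j\le d-1,$$
for some integer $q$, see \cite{Gr}. There are $d-1$ choices of $i_{n+1}$. For each of them the sum $i_1+\dots+i_n$ lies in a fixed block of $d-1$ consecutive integers and determines $i_0$. So there are at most $(d-1)N_n(d)$ solutions.
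\end{proof}

The passage to real polynomials uses the argument of \cite{Gw1} and \cite{Ko}, which we recall.

\begin{lemma}\label{lm:real}
If the origin is an isolated real zero and an isolated complex critical point of a real polynomial $f$, then $L(f)\le\theta(f)+1$.
\end{lemma}

\begin{proof}
We use the maximum norm and write $L=L(f)$. As $n\ge2$, we may assume that $f>0$ on a small punctured closed cube $Q$. For small $\varepsilon>0$ the set $K_\varepsilon=\{x\in Q: f(x)\le\varepsilon\}$ lies in the interior of $Q$, and the maximum $\rho$ of the norm on $K_\varepsilon$ satisfies $\rho\asymp\varepsilon^{1/L}$.

Choose a point where this maximum is attained, depending semialgebraically on $\varepsilon$. After permuting the coordinates and changing their signs, we may assume that its first coordinate is $\rho$ for all small $\varepsilon$. Since the point maximizes $x_1$ on $K_\varepsilon$, we have $f=\varepsilon$ and $\partial_2f=\dots=\partial_nf=0$ there.

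Parametrize the resulting arc by $\rho=x_1$. Along it, $f$ is a Puiseux series in $\rho$ of order $L$, and its derivative is $\partial_1f$. Therefore $\|\nabla f\|\asymp\rho^{L-1}$ along the arc, and $L-1\le\theta(f)$.
\end{proof}

Theorem~\ref{th:n} follows at once from Proposition~\ref{prop:spec} and Lemmas~\ref{lm:count} and~\ref{lm:real}. \qed

\medskip
We turn to the upper bound in Theorem~\ref{th:main}. Assume first that $f$ is irreducible over $\RR$ and has degree $d$. An isolated real zero is a critical point, so $d\ge2$. The polynomial $f$ is square-free over $\CC$, so its projective curve has finitely many singular points and the critical point at the origin is isolated. The equation $i_1+i_2=d+j$ has $d-1-|j|$ admissible solutions for $|j|\le d-1$, which gives
$$N_2(d)=d(d-1)-\lfloor d^2/4\rfloor.$$
Proposition~\ref{prop:spec}, Lemma~\ref{lm:count}(1) and Lemma~\ref{lm:real} now yield $L(f)\le N_2(d)+1\le\frac34d^2$.

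In general, let $f_1,\dots,f_s$ be the real irreducible factors of $f$ which vanish at the origin, repeated according to their multiplicities. Each of them has an isolated real zero there. If $d_1,\dots,d_s$ are their degrees, then
$$L(f)\le\sum L(f_i)\le\tfrac34\sum d_i^2\le\tfrac34d^2.$$

Next we prove the first assertion of Corollary~\ref{cor:inf}. Let $F$ be the homogenization of $f$. In a neighborhood of the line at infinity, its only real zeros are finitely many points of that line. Near such a point choose an affine chart with coordinates $(s,z)$ centered at the point, where $z=0$ is the line at infinity. Then $|z|\asymp\|x\|^{-1}$, and the bound just proved gives $|F|\ge c|z|^{3d^2/4}$. Since $|f|\asymp|z|^{-d}|F|$, we obtain the required estimate near this point. Near the other points at infinity, $|f|\asymp\|x\|^d$.

Both lower bounds come from the following statement.

\begin{proposition}\label{prop:forms}
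For every odd $k\ge3$ there is a nonnegative real form $F(x,y,z)$ of degree $4k+4$ such that:

\noindent{\em i)} its only zero in $\rP^2$ is $(0:0:1)$;

\noindent{\em ii)} $F(x,\varphi(x),1)\asymp x^{12k^2}$ as $x\to0$, for some real analytic function $\varphi$ with $\varphi(0)=0$.
\end{proposition}

Indeed, let $d\ge16$ be divisible by $8$ and take $k=d/4-1$. Then $F(x,y,1)$ has an isolated real zero with exponent at least $12k^2=\frac34(d-4)^2$. For arbitrary $d\ge16$ we replace $d$ by $8\lfloor d/8\rfloor\ge d-7$ and obtain $L(d)\ge\frac34(d-11)^2$.

Further, for $d=4k+4$ the polynomial $F(1,y,z)$ is positive on $\RR^2$. At the point $(\varphi(x)/x,1/x)$, whose norm has order $|x|^{-1}$, its value has order $x^{12k^2-d}$. This is the second assertion of Corollary~\ref{cor:inf}. Thus it remains only to prove Proposition~\ref{prop:forms}.

\section{Nonnegative forms with one zero}\label{sc:forms}

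\subsection{A conic and a cubic equation}

The conic defined by
\begin{equation}\label{eq:conic}
\begin{split}
Q(X_1,X_2,X_3)&=X_1^2+X_2^2+X_3^2-2(X_1X_2+X_1X_3+X_2X_3)\\
&=(X_3-X_1-X_2)^2-4X_1X_2
\end{split}
\end{equation}
is tangent to the three coordinate lines. U.~Persson \cite{Pe} used its pull-backs under the maps $X_i=x_i^k$. They have degree $2k$ and $3k$ singular points of type $A_{k-1}$, so their total Milnor number is asymptotically $\frac34$ of the square of the degree. We need the same amount at a single point. To this end we replace the coordinates $x_i$ by the roots of a cubic equation.

Let $\xi_1,\xi_2,\xi_3$ be the roots of
\begin{equation}\label{eq:cubic}
\xi(\xi-u)(\xi-v)=w,
\end{equation}
and put
$$X_i=\xi_i^k(\xi_i-v),\qquad \Phi_k(u,v,w)=Q(X_1,X_2,X_3).$$
Since $Q$ is symmetric, $\Phi_k$ is a polynomial in $u,v,w$ with integer coefficients. It is weighted homogeneous of degree $2k+2$ when $u,v,w$ have weights $1,1,3$. For example,
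$$\Phi_3(u,1,w)=(8u^2-4u+1)w^2+2u^3(4u^2-3u+1)w+u^6(u-1)^2,$$
and the discriminant of this polynomial with respect to $w$ is $16u^9(2u-1)$.

\subsection{The local calculation}

\begin{lemma}\label{lm:local}
Let $k\ge3$. Near $(u,w)=(0,0)$ one has
$$\Phi_k(u,1,w)=g^2-4w^ke,\qquad g=u^k(1-u)+wh,$$
where $e$ and $h$ are real analytic functions of $(u,w)$ equal to $1$ at the origin.
\end{lemma}

\begin{proof}
Put $v=1$. At $u=w=0$ equation \eqref{eq:cubic} has the simple root $1$. Let $\xi_3$ be the corresponding real analytic root. Then
$$\xi_3-1=\frac{w}{\xi_3(\xi_3-u)},\qquad s:=\xi_1+\xi_2=1+u-\xi_3,\qquad q:=\xi_1\xi_2=\frac w{\xi_3}.$$
The functions $s$ and $q$ are real analytic and vanish at the origin. We have
$$X_1X_2=q^k(1-s+q)=w^ke,\qquad e(0,0)=1.$$

Set $g=X_3-X_1-X_2$, so that $\Phi_k=g^2-4w^ke$ by \eqref{eq:conic}. For $j\ge3$ the power sum $\xi_1^j+\xi_2^j$ is a polynomial in $s,q$ without constant or linear terms. Hence $X_1+X_2$ is real analytic and vanishes to order at least two. Since $X_3=w\,\xi_3^{k-1}/(\xi_3-u)$, we get $\partial g/\partial w=1$ at the origin.

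Finally, for $w=0$ the roots are $0,u,1$, so $g(u,0)=u^k(1-u)$. This gives the stated form of $g$.
\end{proof}

\begin{lemma}\label{lm:sign}
Let $k\ge3$ be odd. There is a neighborhood $\Omega$ of the origin in $\RR^2$ such that $\Phi_k(u,1,w)>0$ for all $(u,w)\in\Omega\setminus\{0\}$ with $u\ge0$.
\end{lemma}

\begin{proof}
Choose $\Omega$ so that on it Lemma~\ref{lm:local} applies and
$$|u|<1,\qquad |w|<\tfrac1{32},\qquad h>\tfrac12,\qquad 0<e<2.$$
If $w<0$, then $\Phi_k\ge-4w^ke>0$, because $k$ is odd. If $w=0$, then $u\ne0$ and $\Phi_k=u^{2k}(1-u)^2>0$. If $w>0$ and $u\ge0$, then $g>w/2$, and so $\Phi_k>w^2/4-8w^k>0$.
\end{proof}

\subsection{The forms}

\begin{proof}[Proof of Proposition~\ref{prop:forms}]
For a large constant $K>0$ put
$$u=y^2,\qquad v=z^2+K(x^2+y^2),\qquad w=yz^5-x^6,$$
and let $F=\Phi_k(u,v,w)$. This is a form of degree $2(2k+2)$. The functions $U=u/v$ and $W=w/v^3$ are well defined on $\rP^2$, and
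$$F=v^{2k+2}\,\Phi_k(U,1,W).$$
They satisfy
$$0\le U\le K^{-1},\qquad |W|\le K^{-1/2}+K^{-3}.$$
Thus for large $K$ the point $(U,W)$ always lies in $\Omega$. By Lemma~\ref{lm:sign}, the form $F$ is nonnegative and vanishes exactly where $u=w=0$, that is, at $(0:0:1)$. This proves i).

Now put $z=1$ and regard $g(U,W)$ as a function of $(x,y)$. Its linear part at the origin is $y$. Hence the equation $g(U,W)=0$ defines a real analytic arc $y=\varphi(x)$ with $\varphi(0)=0$. Along this arc $W=-U^k(1+o(1))$. In particular, $y-x^6=O(y^{2k})$, and therefore
$$y\sim x^6,\qquad U\sim x^{12},\qquad W\sim-x^{12k}.$$
As $g$ vanishes on the arc and $k$ is odd, Lemma~\ref{lm:local} gives
$$F(x,\varphi(x),1)=-4v^{2k+2}\,W^k\,e(U,W)\sim4x^{12k^2}.$$
This proves ii), and completes the proofs of Theorem~\ref{th:main} and Corollary~\ref{cor:inf}.
\end{proof}

\section{Remarks and problems}\label{sc:rmk}

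\noindent I. The polynomials $F(x,y,1)$ have quadratic part $y^2$, so their critical points are of type $A$. Together with Theorem~\ref{th:main}, this shows that in the plane no other type of singularity gives a larger leading coefficient. We have not determined the lower order terms.

\begin{problem}
Find the exact value of $L(d)$.
\end{problem}

\noindent II. In two variables, a non-isolated complex singularity comes from a multiple factor, and this is why Theorem~\ref{th:main} needs no extra hypothesis. For $n\ge3$ an isolated real zero of an irreducible polynomial may lie on a complex critical locus of positive dimension. Our argument does not apply to such zeros.

\begin{problem}
Is there an absolute constant $C$ such that $L(f)\le C\,N_n(d)$ for every real polynomial of degree $d$ in $n$ variables with an isolated real zero?
\end{problem}

\noindent III. For $n\ge3$ we have no examples matching Theorem~\ref{th:n}. The first case is that of three variables, where $a_3=\frac23$.

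\begin{problem}
Find the best leading coefficient in Theorem~\ref{th:n} for $n\ge3$.
\end{problem}

\end{document}
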